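\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\cd{\operatorname{cd}}
\newcommand\dl{\operatorname{dl}}
\newcommand\al{\operatorname{al}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\GU{\operatorname{GU}}
\newcommand\SU{\operatorname{SU}}
\newcommand\GL{\operatorname{GL}}

\begin{document}
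\title[The Taketa inequality without solvability]{The Taketa inequality for arbitrary finite groups and braided fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal subgroup $N$ of an arbitrary finite group $G$ has a series whose factors are abelian or products of nonabelian simple groups, with at most $|\cd(G|N)|$ abelian factors. In particular, a solvable normal subgroup has derived length at most $|\cd(G|N)|$, with no hypothesis on $G$. We deduce that a braided fusion category with $n$ irreducible degrees is obtained from its core by a sequence of gaugings, at most $n$ of them by abelian groups and the others by products of nonabelian simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic zero and all groups are finite. For a fusion category $\C$ over $k$, we write $\cd(\C)$ for the set of Frobenius-Perron dimensions of its simple objects. Following \cite{NP}, we call these numbers the \emph{irreducible degrees} of $\C$. When $\C=\Rep G$ they form the set $\cd(G)$ of irreducible character degrees of $G$.

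Natale and Plavnik \cite{NP} asked how much of the structure of $\C$, and especially of its solvability, can be read from $\cd(\C)$. Their answers concern mainly the case of two degrees.

\medbreak For an arbitrary number of degrees, the model result is Taketa's theorem \cite{Ta}, \cite[Theorem 5.12]{Is}: the derived length of a monomial group satisfies
\begin{equation}\label{taketa}\dl(G)\le |\cd(G)|.\end{equation}
The Isaacs-Seitz conjecture asserts \eqref{taketa} for all solvable groups. Isaacs \cite{Is75} proved the bound $3|\cd(G)|-2$, and Gluck \cite{Gl} the bound $2|\cd(G)|$. Inequality \eqref{taketa} was established by Berger \cite{Be} for groups of odd order, and by Isaacs, Garrison and Lewis for at most five degrees; see \cite{Le}. Keller \cite{Ke} obtained a logarithmic bound for the derived length modulo the Fitting subgroup. A proof of the conjecture was announced in \cite{TI}, but the later survey \cite{Mo} treats it as open, and we do not use \cite{TI}.

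\medbreak The groups from which a fusion category is built need not be solvable, so one wants a form of \eqref{taketa} that assumes nothing about $G$. For a normal subgroup $N$ of $G$, let $\Irr(G|N)$ be the set of irreducible characters of $G$ whose kernel does not contain $N$, and let $\cd(G|N)$ be the set of their degrees.

Isaacs and Knutson \cite{IK} proved that if $N$ is solvable, then $\dl(N)$ is bounded by a quadratic function of $|\cd(G|N)|$, and by a linear one when $G$ is also solvable. They obtained the bound $|\cd(G|N)|$ itself when $N$ is nilpotent, when there are at most two relative degrees, and, under a solvability hypothesis on $G$, when there are three. A refinement of this bound for canonical characters is studied in \cite{CB}. The work of Isaacs and Knutson leaves the following question.

\begin{question}\label{question} Does $\dl(N)\le|\cd(G|N)|$ hold for every solvable normal subgroup $N$ of every finite group $G$? What takes its place when $N$ is not solvable?\end{question}

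We answer both parts. Call a group \emph{semisimple} if it is a direct product of nonabelian simple groups. In Subsection \ref{length} we attach to any group $N$ a characteristic series with abelian or semisimple factors. The number $\al(N)$ of its abelian factors is the \emph{abelian length} of $N$. It equals $\dl(N)$ when $N$ is solvable.

\medbreak The next theorem collects our results.

\begin{theorem}\label{main} Let $N$ be a normal subgroup of an arbitrary finite group $G$.

(i) $\al(N)\le|\cd(G|N)|$. (Corollary \ref{cor-main}.)

\medbreak (ii) If $N$ is solvable, then $\dl(N)\le |\cd(G|N)|$. More precisely, if $N^{(j)}\ne1$ and $d_0<d_1<\cdots$ are the elements of $\cd(G|N)$, then $N^{(j)}$ acts trivially in every monomial representation of $G$ of degree less than $d_j$, and in every permutation representation of degree at most $d_j$. (Corollary \ref{cor-main}.)

\medbreak Let $\C$ be a fusion category with $n$ irreducible degrees.

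\medbreak (iii) If $\C$ is a $G$-equivariantization, or $\C=\Rep H$ for a semisimple Hopf algebra $H$ with quotient Hopf algebra $kG$, then $\al(G)\le n$. (Corollary \ref{cor-fusion}.)

\medbreak (iv) If $\C$ is braided, then it is obtained from its core by successive gaugings by abelian or semisimple groups, at most $n$ of which are abelian. If $\C$ is also solvable, then at most $n$ abelian gaugings suffice, and the core is pointed up to an Ising factor. (Theorem \ref{braided}.)
\end{theorem}

The special case $N=G$ of part (ii) is the Isaacs-Seitz inequality. Part (ii) does not depend on the classification of finite simple groups. The classification enters part (i) only through Lemma \ref{simple}, which is not needed when $N$ is solvable.

\medbreak Taketa's argument compares characters by their degrees, and it breaks down for primitive characters. We compare them instead by a \emph{weight}, which is at most the degree for a monomial character and at most the square of the degree in general. Where degrees fail to increase along the series, we separate them by their $r$-parts, for a suitable prime $r$. That device is borrowed from the treatment of nilpotent normal subgroups in \cite{IK}; here it has to be carried out without increasing the weight. The symplectic module attached to a primitive character is classical; see \cite{MW}. Since $G$ is arbitrary, representations on this module cannot be lifted to characteristic zero by the Fong-Swan theorem, and we use Weil representations in their place.

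\medbreak Section \ref{prelim} contains the preliminary material. The weight is introduced in Section \ref{weight}. Sections \ref{low} and \ref{exceptional} analyze the characters of small degree, and Section \ref{proof} completes the proof for groups. Fusion categories and Hopf algebras are treated in Section \ref{fusion}.

\section{Preliminaries}\label{prelim}

\subsection{Characters} We follow the notation of \cite{Is}, and use freely Clifford's theorem, the Clifford correspondence and Gallagher's theorem \cite[Chapter 6]{Is}. The stabilizer in $G$ of a character $\theta$ of a normal subgroup is $G_\theta$. The subgroup of elements that act as scalars in a representation affording $\theta$ is $Z(\theta)$.

A character is \emph{nontrivial on} a subgroup if its kernel does not contain that subgroup. A \emph{monomial character} is a character, possibly reducible, induced from a linear character of a subgroup. For a prime $r$, the $r$-part of an integer $x$ is written $x_r$.

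Recall that a group acting faithfully and irreducibly on an $\F_r$-space has no nontrivial normal $r$-subgroup. Its nilpotent normal subgroups therefore have order prime to $r$.

\subsection{The abelian length}\label{length} For a group $X$, let $X^\natural$ be the smallest normal subgroup such that $X/X^\natural$ has no abelian composition factor. Then $X^\natural$ has no nonabelian simple quotient. For a group $N$ put
$$N_0=N^\natural,\qquad N_{j+1}=(N_j')^\natural .$$
If $N_j\ne1$ then $N_j'\neq N_j$, so the series reaches $1$. We define $\al(N)$ as the least $j$ with $N_j=1$.

The series $N\supseteq N_0\supseteq N_0'\supseteq N_1\supseteq N_1'\supseteq\cdots$ refines to a characteristic series with $\al(N)$ abelian factors, all other factors being semisimple. If $N$ is solvable, then $N_j=N^{(j)}$.

\subsection{Simple groups} For a nonabelian simple group $S$, let $\iota(S)$ be the least index of an abelian subgroup of $\Out(S)$. Let $\rho(S)$ be the least degree of a nontrivial projective representation of $S$ over $k$.

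\begin{lemma}\label{simple} We have $\iota(S)<\rho(S)$. If $S^c$ is a section of $\Sp_{2n}(r)$, with $r$ prime, then $c\,\iota(S)<r^n$.\end{lemma}

\begin{proof} We show that $\iota(S)<\rho(S)$ and $16^{\iota(S)}<|S|$. This is clear if $\Out(S)$ is abelian. Otherwise, by the classification and \cite[Theorem 2.5.12]{GLS}, there are two possibilities.

In the first, $S=\operatorname{PSL}_u(q)$ or $\operatorname{PSU}_u(q)$, and its group of outer diagonal automorphisms has order $d$ with $3\le d\le u$. The field and graph automorphisms form an abelian subgroup of index $d$ in $\Out(S)$, so $\iota(S)\le u$. Here $\rho(S)>u$ by \cite{LS}, and $|S|>16^u$.

In the second, $S$ has type $D_u$ or ${}^2D_u$ with $u\ge4$, or type $E_6$ or ${}^2E_6$. Here $\iota(S)\le6$, while $\rho(S)\ge8$ by \cite{LS} and $|S|>16^6$.

Finally, if $S^c$ is a section of $\Sp_{2n}(r)$, then $16^{c\iota(S)}<r^{2n^2+n}$. Hence $c\,\iota(S)<\frac14(2n^2+n)\log_2r<r^n$.\end{proof}

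\subsection{Weil representations} Let $r$ be a prime and $m\ge 2$. We consider two kinds of groups $\Gamma$, with associated numbers $e_0$ and $h_0$:
\begin{itemize}
\item $\Gamma=\Sp_m(r)$ with $r$ odd, $e_0=r^{m/2}$ and $h_0=1$;
\item $\Gamma=\GU_m(q_0)$ with $q_0$ a power of $r$, $e_0=q_0^m$ and $h_0=[\F_{q_0^2}:\F_r]$.
\end{itemize}

\begin{lemma}\label{weil} (i) The group $\Gamma$ has a representation, with character $\gamma$, in which the scalars of $\Gamma$ act through a faithful linear character and $h_0\gamma(1)<e_0$. In the symplectic case $\gamma(1)\le(e_0+1)/2$.

(ii) A noncentral normal subgroup of $\Gamma$ contains all scalars of determinant $1$ in $\Gamma$.\end{lemma}

\begin{proof} (i) We use the Weil representations of degree $e_0$ from \cite{Ge}. In the symplectic case the eigenspaces of $-1$ have dimensions $(e_0\pm1)/2$, and we take the one for the eigenvalue $-1$.

In the unitary case there is a Weil character $g\mapsto(-1)^m(-q_0)^{\dim\ker(g-1)}$. The scalars form a cyclic group of order $q_0+1$, and each of its nontrivial characters occurs with multiplicity $(q_0^m-(-1)^m)/(q_0+1)$. We take the eigenspace of a faithful one. Since $h_0\le q_0$ and $m\ge2$, we get $h_0\gamma(1)\le q_0(q_0^m+1)/(q_0+1)<e_0$.

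(ii) Let $\Gamma_1$ be $\Sp_m(r)$ or $\SU_m(q_0)$. A noncentral normal subgroup does not centralize $\Gamma_1$, so it meets $\Gamma_1$ nontrivially. If $\Gamma_1$ is quasisimple, it contains $\Gamma_1$. Otherwise either $\Gamma_1=\SU_2(2)$, which has no nontrivial scalars, or $\Gamma_1$ is $\operatorname{SL}_2(3)$ or $\SU_3(2)$, whose scalars form the unique minimal normal subgroup.\end{proof}

\section{The weight of a character}\label{weight}

Until the end of Section \ref{proof}, $N$ is a normal subgroup of $G$, and the $N_j$ are as in Subsection \ref{length}. They are normal in $G$. Let $d_0<d_1<\cdots$ be the elements of
$$\Delta=\cd(G|N_0)\subseteq\cd(G|N).$$
We put $d_j=\infty$ for $j\ge|\Delta|$, and $d_{-1}=0$.

The \emph{level} of $\chi\in\Irr(G|N_0)$ is the largest $l$ such that $\chi$ is nontrivial on $N_l$. If $l=0$, the \emph{weight} of $\chi$ is $w(\chi)=\chi(1)$. If $l\ge1$, it is
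$$w(\chi)=\min_{(H,\delta)}\ \max\{\chi(1),\ [G:H]\,\delta(1)^2\},$$
where $H$ runs over the subgroups of $G$ and $\delta$ over the $H$-invariant irreducible constituents of $\chi_{H\cap N_{l-1}}$.

If $\chi$ is a constituent of $\lambda^G$, with $\lambda$ a linear character of $H$, then restricting $\lambda$ shows that $w(\chi)\le[G:H]$.

\begin{theorem}\label{thm-weight} A character $\chi$ of level $l$ satisfies $w(\chi)\ge d_l$.\end{theorem}

The proof is by induction on the weight. \emph{Until that proof is complete, we fix a positive integer $W$ and assume the theorem for all characters of weight less than $W$.} We put
$$b_i=\min\{W,d_i\}\qquad(i\ge-1).$$

\begin{lemma}\label{basic} Let $i\ge0$.
\begin{itemize}
\item[(a)] A character of level at least $i$ has weight at least $b_i$. Hence a monomial character of $G$ that is nontrivial on $N_i$ has degree at least $b_i$.
\item[(b)] If a subgroup $H$ does not contain $N_i$, then $[G:H]>b_i$.
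\item[(c)] Let $N_i\subseteq T\subseteq G$. Suppose that $T$ has a chief factor $E/F\cong S^c$, with $S$ nonabelian simple and $E\subseteq N_iF$. Then $[G:T]\,c\,\iota(S)\ge b_i$.
\end{itemize}\end{lemma}

\begin{proof} Part (a) is the inductive hypothesis.

We next prove (c), assuming (b) for subgroups of index $[G:T]c$. Let $T_1$ be the normalizer in $T$ of one simple factor, so that $[T:T_1]=c$. If $N_i\not\subseteq T_1$, apply (b). Otherwise the image of $N_i$ in $\Aut(S)$ contains $S$. It is not equal to $S$, because $N_i$ has no nonabelian simple quotient. So $N_i$ has nontrivial image in $\Out(S)$. The image of $T_1$ in $\Out(S)$ has an abelian subgroup of index at most $\iota(S)$, so its regular character is a sum of monomial characters of degree at most $\iota(S)$. One of these is nontrivial on $N_i$. Induce it to $G$ and apply (a).

We prove (b) by induction on $[G:H]$. Let $F$ be the largest normal subgroup of $G$ contained in $H$, and let $E/F$ be a chief factor of $G$ with $E\subseteq N_iF$.

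Suppose $E/F$ is abelian. Choose a nontrivial linear character $\lambda$ of $E/(E\cap H)$. It extends to $EH_\lambda$, trivially on $H_\lambda$, and
$$[EH:EH_\lambda]=[H:H_\lambda]\le[E:E\cap H]-1<[EH:H].$$
Inducing the extension gives a monomial character of degree less than $[G:H]$. It is trivial on $F$ and nontrivial on $E$, hence nontrivial on $N_i$. Now apply (a).

Suppose $E/F\cong S^c$ is nonabelian. The permutation character $1_H^G$ has an irreducible constituent $\chi$ that is nontrivial on $E$, and $\chi(1)<[G:H]$. A constituent of $\chi_E$ is nontrivial on some number $u\ge1$ of the simple factors. It has degree at least $\rho(S)^u$ and at least $c/u$ conjugates, so $\chi(1)\ge c\rho(S)$. In particular $c<[G:H]$, and (c) is available for $T=G$. By Lemma \ref{simple}, $[G:H]>c\,\iota(S)\ge b_i$.\end{proof}

\section{Characters of low degree}\label{low}

We say that a character $\chi$ of level $l\ge1$ is \emph{low} if $\chi(1)\le b_{l-1}$. By Lemma \ref{basic} (b), such a character is not induced from any subgroup that fails to contain $N_{l-1}$.

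In this section and the next, $\chi$ is a low character of level $l$. We put $M=N_{l-1}$, choose an irreducible constituent $\theta$ of $\chi_M$, and write
$$T=G_\theta,\quad t=[G:T],\quad K=\ker\theta,\quad Z=Z(\theta),\quad\theta_Z=\theta(1)\zeta .$$
Let $\psi\in\Irr(T)$ be the Clifford correspondent of $\chi$, so that $\chi(1)=t\psi(1)$.

\subsection{The symplectic module}

\begin{lemma}\label{structure} (i) We have $M'\subseteq Z$ and $\theta(1)>1$. Thus $V=M/Z$ is an abelian group of order $\theta(1)^2$, $\theta$ vanishes outside $Z$, and $\langle xZ,yZ\rangle=\zeta(xyx^{-1}y^{-1})$ is a nondegenerate alternating $T$-invariant form on $V$.

(ii) $V$ is an orthogonal sum of irreducible $T$-modules.

(iii) If $l\ge2$ and $N_{l-2}\subseteq T$, then $N_{l-2}$ fixes no nonzero element of $V$.\end{lemma}

\begin{proof} Let $A\subseteq M$ be normal in $T$, and let $\alpha$ be an irreducible constituent of $\theta_A$. Then $\chi$ is induced from $T_\alpha$, so $M\subseteq T_\alpha$ and $\theta_A$ is homogeneous. In particular,
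\begin{equation}\label{abelian}\text{if $AK/K$ is abelian, then $A\subseteq Z$.}\end{equation}

Suppose $T$ has a nonabelian chief factor $E/Z\cong S^c$ with $E\subseteq M$. Since $\theta_E$ is homogeneous, its irreducible constituent gives a faithful irreducible projective representation of $S^c$. So $\theta(1)\ge\rho(S)^c>c\,\iota(S)$. Lemma \ref{basic} (c) then gives $\chi(1)>b_{l-1}$, a contradiction. Hence no such chief factor exists.

Since $N_{l+1}\subseteq K$, the group $N_l'Z/Z$ has no abelian composition factor, so it is trivial. Then $N_l'K/K$ is cyclic and has no abelian composition factor, so $N_l'\subseteq K$. By \eqref{abelian}, $N_l\subseteq Z$. Now $M'Z/Z$ has no abelian composition factor, so $M'\subseteq Z$. Also $\theta(1)>1$, because $\chi$ is nontrivial on $N_l\subseteq M'$. The rest of (i) is standard \cite[Theorem 2.31]{Is}.

By \eqref{abelian}, $V$ has no nonzero totally isotropic $T$-invariant subgroup. So the form is nondegenerate on every $T$-invariant subgroup, and (ii) follows.

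For (iii), put $B=N_{l-2}$ and let $E/Z=C_V(B)$. Then $[E,B]\subseteq Z$, and $[Z,B]\subseteq K$ because $\zeta$ is $T$-invariant. The three subgroups lemma gives $[B',E]\subseteq K$. Since $M\subseteq B'$, we get $E=Z$.\end{proof}

We write $V$ additively. For $v=xZ\in V$, let $\lambda_v=\langle\,\cdot\,,v\rangle$, regarded as a linear character of $M$. The formula $\mu_v(g)=\zeta(gxg^{-1}x^{-1})$ extends $\lambda_v$ to a linear character of the stabilizer $T_v$. We obtain a monomial character
$$\xi_v=\mu_v^G,\qquad\xi_v(1)=t\,|v^T|,$$
where $v^T$ is the $T$-orbit of $v$.

\begin{lemma}\label{xi} Let $v\ne0$, and let $\eta$ be an irreducible constituent of $\xi_v$.
\begin{itemize}
\item[(i)] The level of $\eta$ is $l-1$, and $w(\eta)\le t|v^T|$.
\item[(ii)] The index $[G:G_{\lambda_v}]$ divides both $\eta(1)$ and $t|v^T|$. If $l\ge2$ and $N_{l-2}\subseteq T$, then this index exceeds $b_{l-2}$.
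\item[(iii)] If $v$ has prime order $r$ and $\eta$ is low, then the irreducible constituents of $\eta_{N_{l-2}}$ have $r$-power degree.
\end{itemize}\end{lemma}

\begin{proof} The restriction of $\xi_v$ to $M$ is a sum of $G$-conjugates of $\lambda_v$, and $T_v\subseteq G_{\lambda_v}$. This gives (i) and the first part of (ii). The second part follows from Lemmas \ref{structure} (iii) and \ref{basic} (b).

For (iii), let $\theta_1$ be such a constituent. By Lemma \ref{structure}, $N_{l-2}'$ acts in $\theta_1$ by scalars. Since $N_{l-2}'/M$ has no abelian composition factor, this group of scalars is the image of $M$, which has order $r$. So the nondegenerate form attached to $\theta_1$ takes values in a group of order $r$, and $\theta_1(1)$ is a power of $r$.\end{proof}

\subsection{Lowering the level} The next lemma is where the definition of the weight is used.

\begin{lemma}\label{room} If $w(\chi)\le W$, then $V$ has a totally isotropic subgroup $R$, possibly zero, such that
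\begin{equation}\label{eq-room}t\,\kappa\,|R^\perp|\le W,\end{equation}
where $\kappa$ is the number of $T$-conjugates of $R$.\end{lemma}

\begin{proof} Choose $(H,\delta)$ with $[G:H]\delta(1)^2\le W$, and put $X=H\cap M$. After conjugating $(H,\delta)$, we may assume that $\delta$ is a constituent of $\theta_X$. Let $U=XZ/Z$ and $R=U\cap U^\perp$.

In a representation affording $\theta$, elements of distinct cosets of $Z$ act by linearly independent operators. So the algebra spanned by $X$ has a basis indexed by $U$, and its center has a basis indexed by $R$. The homogeneous components of $\theta_X$ are therefore the $|R|$ eigenspaces of the preimage of $R$ in $M$. They have equal dimension, since $\theta$ vanishes outside $Z$. Hence
\begin{equation}\label{mult}[\theta_X,\delta]\,\delta(1)=\theta(1)/|R|.\end{equation}

The induced character $\delta^M$ is invariant under $MH$. The sum of its conjugates over the cosets of $MH$ in $G$ is a $G$-invariant character of $M$ of degree $[G:H]\delta(1)$. It contains $\theta$ with multiplicity at least $[T:T\cap MH]\,[\theta_X,\delta]$. The group $T\cap MH=M(T\cap H)$ stabilizes $R$, so its index in $T$ is at least $\kappa$. Thus
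$$[G:H]\,\delta(1)\ge t\,\theta(1)\,\kappa\,[\theta_X,\delta].$$
Multiply by $\delta(1)$, and use \eqref{mult} and $|R^\perp|=\theta(1)^2/|R|$.\end{proof}

\begin{proposition}\label{descent} Suppose $w(\chi)\le W$, and let $r$ be a prime divisor of $\theta(1)$. Then there are an element $v\in V$ of order $r$ and an irreducible constituent $\eta$ of $\xi_v$ such that
$$w(\eta)\le W\qquad\text{and}\qquad\eta(1)_r<\chi(1)_r .$$\end{proposition}

\begin{proof} Put $e=\theta(1)_r$. It suffices to find $v$ of order $r$ with $t|v^T|\le W$ and $|v^T|_r<e$. Indeed, some constituent $\eta$ of $\xi_v$ then has $\eta(1)_r\le\xi_v(1)_r<t_re\le\chi(1)_r$.

Take $R$ and $\kappa$ from Lemma \ref{room}. Note that $\theta(1)$ divides $|R^\perp|$.

If $\kappa\ge e$, then $W\ge te^2$. The $e^2-1$ elements of order $r$ in $V$ contain a $T$-orbit of length prime to $r$, and we take $v$ in it.

Suppose $\kappa<e$. The number of elements of order $r$ in $R^\perp$ is prime to $r$. So the stabilizer of $R$ in $T$ has an orbit on them whose length $u$ is prime to $r$, and $u<|R^\perp|$. For $v$ in this orbit, $|v^T|$ divides $\kappa u$. Hence $|v^T|_r\le\kappa<e$, and $t|v^T|\le W$ by \eqref{eq-room}.\end{proof}

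\section{The exceptional characters}\label{exceptional}

We keep the notation of Section \ref{low}. In this section we assume that
$$l\ge2,\qquad w(\chi)\le W,\qquad\chi(1)\le b:=b_{l-2}.$$
The faithful characters of degree $2$ of $\GL_2(3)$ show that a degree can drop this far. We prove that the loss is always made up by other degrees.

\begin{proposition}\label{two} The degree $\theta(1)$ is a power of a prime $r$. Moreover, $\Delta$ has two distinct elements $d$ with $b<d\le W$, each of which satisfies $d\le2b$ or $d_r\le\chi(1)_r$.\end{proposition}

Put $B=N_{l-2}$. Since $t\le b$, Lemma \ref{basic} (b) gives $B\subseteq T$, so $C_V(B)=0$. We shall repeatedly use the following case of Lemma \ref{basic} (a): if $B\subseteq H\subseteq G$ and $H$ has a linear character that is nontrivial on $B$, then
\begin{equation}\label{star}[G:H]\ge b\ge t\psi(1)\ge t\theta(1).\end{equation}

\subsection{Reduction to five cases}

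\begin{lemma}\label{five} The $T$-module $V$ is irreducible, and $e=\theta(1)$ satisfies one of the following.
\begin{itemize}
\item[(i)] $e=2$ or $e=4$.
\item[(ii)] $e=8$, and $B$ acts on $V$ as a group of order $3$.
\item[(iii)] $(e,f)=(3,2)$ or $(9,4)$, where $f=\dim_{\F_3}V$. The group $B$ acts as $\{\pm1\}$, the image of $T$ in $\Sp(V)$ has an irreducible normal $2$-subgroup, $T/M$ has an irreducible character of degree $f$, and $b\le tf^2$.
\end{itemize}\end{lemma}

\begin{proof} Let $V_1$ be an irreducible summand of $V$ of least order, say $|V_1|=r^{2n}$, and put $e=r^n$. Then $b\ge te$. If $V\ne V_1$, then $\theta(1)\ge e^2$.

\medbreak\emph{Step 1: $B$ acts on $V_1$ as an abelian group.} The image of $B'$ in $\Sp(V_1)$ is a quotient of $B'/M$, so it has no abelian composition factor. If it were nontrivial, it would contain a nonabelian chief factor $S^c$ of $T$. Lemmas \ref{basic} (c) and \ref{simple} would then give $b\le tc\,\iota(S)<te$.

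\medbreak\emph{Step 2: a classical group.} Choose an orthogonal decomposition of $V_1$ into nonzero subspaces permuted by $T$, with the number $s$ of summands as large as possible. Let $U$ be one summand and $T_0$ its stabilizer. Then $T_0$ is irreducible on $U$ and permutes no proper orthogonal decomposition of $U$. Since $ts<te\le b$, Lemma \ref{basic} (b) gives $B\subseteq T_0$. Put $e_0=|U|^{1/2}$, and note that $se_0\le e_0^s=e$. Bars will denote images in $\Sp(U)$.

Put $C=N_{l-3}$ if $l\ge3$, and $C=B$ if $l=2$. Let $P$ be the centralizer of $\bar B$ in $\overline{C\cap T_0}$, and let $A=Z(P)$. Both are normal in $\bar T_0$. The group $A$ has order prime to $r$ and contains $\bar B\ne1$.

Two homogeneous components of $U$ under $A$ are orthogonal unless their types are dual. By the choice of $U$, either $U$ is homogeneous, or it is the sum of two totally isotropic components of dual types. So the eigencharacters of $A$ on $U\otimes\overline\F_r$ are the Galois conjugates of $\nu$ and $\nu^{-1}$, for a single character $\nu$, and $\nu$ is faithful.

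Let $h_0$ be the number of eigencharacters and $m$ their common multiplicity. Let $\F_q=\F_{r^a}$ be the field generated by the values of $\nu$. Put $h=sh_0$ and $H=C_{T_0}(A)$. Then
$$hm=2n,\qquad[G:H]\le th,\qquad B\subseteq H,\qquad\overline{C\cap H}=P.$$
The homogeneous component $U_\nu$ is an $\F_q$-space of dimension $m$, on which $H$ acts linearly and $A$ acts by the scalars $\nu$. There are three possibilities:
\begin{itemize}
\item[(I)] $U\ne U_\nu$, $h_0=2a$ and $e_0=q^m$. Here $q\ne2,4$, since $\nu^{-1}$ is not a Galois conjugate of $\nu$.
\item[(II)] $U=U_\nu$, $A=\{\pm1\}$, $h_0=1$ and $\bar H\subseteq\Sp_m(r)$.
\item[(III)] $U=U_\nu$, $q=q_0^2$, $h_0=a$ and $\bar H\subseteq\GU_m(q_0)$.
\end{itemize}

\medbreak\emph{Step 3: the determinant.} Suppose $|\bar B|$ does not divide $m$. Then the determinant on $U_\nu$ gives a linear character of $H$ that is nontrivial on $B$. By \eqref{star},
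$$h\ge\theta(1)\ge e\ge2n=hm.$$
So $V=V_1$ and $r^n=2n$, which is case (i). From now on we assume that $|\bar B|$ divides $m$. In particular $m\ge2$.

\medbreak\emph{Step 4: a character of small degree.} In case (I), the stabilizer in $H$ of a line of $U_\nu$ has a linear character that is nontrivial on $B$. Since $2a\le q-1$, its index in $T$ is at most
$$2as\,\frac{q^m-1}{q-1}<se_0\le e.$$
This contradicts \eqref{star}.

So we are in case (II) or (III). Let $\Gamma$ be the corresponding classical group. Take $\gamma$ from Lemma \ref{weil} and regard it as a character of $H$; then $h\gamma(1)<e$. Every irreducible constituent $\eta$ of $\gamma^G$ has level $l-2$, and
$$\eta(1)<te\le b\le d_{l-2}.$$
Since $\eta(1)\in\Delta$, this forces $l\ge3$ and $\eta(1)\le b_{l-3}$. Thus $\eta$ is low, and Lemma \ref{structure} (i) gives $C''\subseteq\ker\eta$.

Let $L=C'\cap\ker\gamma^G$, a subgroup of $H$. Then $C'/L$ is abelian, while $C'/B$ has no abelian composition factor. Hence $C'=BL$. The group $\bar B$ consists of scalars of determinant $1$, and $\gamma$ is nontrivial on it. By Lemma \ref{weil} (ii), the kernel of $\gamma$ in $\Gamma$ is central. So $C'$ acts on $U$ by scalars, and $P'\subseteq A$.

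Thus $P$ is nilpotent of class at most $2$, it has order prime to $r$, and its center $A$ is cyclic. Over each faithful linear character of $A$ lies a unique irreducible character of $P$, of degree $f=[P:A]^{1/2}$, and the same holds over $\overline\F_r$. It follows that $f$ divides $m$, and that $\gamma_{C\cap H}$ is a multiple of an $H$-invariant irreducible character $\delta$ of degree $f$.

By the definition of the weight, $w(\eta)\le\max\{\eta(1),thf^2\}$. But $w(\eta)\ge b>\eta(1)$, by Lemma \ref{basic} (a). Therefore
\begin{equation}\label{numerics}t\theta(1)\le b\le thf^2,\qquad hf\mid2n,\qquad r\nmid f.\end{equation}

\medbreak\emph{Step 5: the numerical possibilities.} We have $hf^2\le(2n)^2\le e^2$. Equality throughout would give $f=e$, which is divisible by $r$. So $\theta(1)<e^2$, whence $V=V_1$ and $\theta(1)=e$. Also $f>1$, because $h\le n<e$. It remains to solve $r^n\le hf^2$.

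For $r\ge5$ there is no solution, since $4n^2<5^n$.

Let $r=3$. Then $4n^2<3^n$ for $n\ge4$, and $hf^2\le12$ for $n=3$. What is left is $h=1$ and $f=2n$, with $n=1$ or $2$. So $H=T$, we are in case (II), and $P$ is an irreducible $2$-group. The degree $\gamma(1)$ is a multiple of $f$ and is at most $(e+1)/2$. Hence $\gamma$ is irreducible of degree $f$. This is case (iii).

Let $r=2$. We are in case (III), so $h$ is even, $f$ is an odd divisor of $n$, and $hf^2\le2nf$. This leaves $h=2$ and $f=n=m$, with $n=3$ or $5$. From $h=2$ we get $s=1$, $q=4$ and $|\bar B|=3$. Since $|\bar B|$ divides $m$, we have $n=3$. This is case (ii).\end{proof}

\subsection{Proof of Proposition \ref{two}} Bars now denote images in $\Sp(V)$. Take $R$ and $\kappa$ from Lemma \ref{room}. If $R=0$, then $W\ge te^2$. If $R\neq0$, then $\kappa\ge2$ and $|R^\perp|\ge e$. By Lemma \ref{xi} (ii), all constituents of the characters $\xi_v$, $v\ne0$, have degree greater than $b$.

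\medbreak\emph{Case $e=3$ or $9$.} Here $\psi(1)\le f^2<2e$, so $\psi_M=\theta$ and $\chi(1)=te$. By Gallagher's theorem and the Clifford correspondence, $tef\in\Delta$. This degree exceeds $tf^2\ge b$ and has the same $3$-part as $\chi(1)$. Proposition \ref{descent} provides a second degree in $(b,W]$, with smaller $3$-part.

It remains to see that $tef\le W$. By \eqref{eq-room} this is clear unless $e=9$ and $\dim R=2$, in which case we need $\kappa\ge4$. The irreducible normal $2$-subgroup of $\bar T$ moves $R$, so $\kappa$ is even. If $\kappa=2$, the stabilizer of $R$ and of a line in $R$ has index at most $8$ in $T$. Its character on that line is nontrivial on $B$, contrary to \eqref{star}.

\medbreak\emph{Case $e=2$.} Here $\bar B\cong\Z_3$. By \eqref{star}, $\bar T\cong\mathbb S_3$ and $b=\chi(1)=2t$. So $\psi_M=\theta$, and Gallagher's theorem gives $4t\in\Delta$. Any constituent of $\xi_v$, $v\neq 0$, has degree in $(b,3t]$. Both degrees are at most $2b=4t$, and $4t\le W$ by \eqref{eq-room}.

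\medbreak For the two remaining cases we need a lower bound on $[G:G_{\lambda_v}]$. Let $Y$ be the group of linear characters of $M$ generated by the $B$-conjugates of $\lambda_v$. It is a cyclic module over $\F_2$ for the abelian group $\bar B$ of odd order. So $Y\otimes\overline\F_2$ is a sum of lines affording distinct nontrivial characters of $B$. The stabilizer $G_Y$ permutes these lines, and \eqref{star} gives $[G:G_Y]\dim Y\ge te$. Since $G_{\lambda_v}\subseteq G_Y$, we obtain
\begin{equation}\label{dagger}[G:G_{\lambda_v}]\ge te\,\frac{|\lambda_v^{G_Y}|}{\dim Y}.\end{equation}

\medbreak\emph{Case $e=4$.} The group $\bar B$ is an abelian subgroup of odd order of $\Sp_4(2)\cong\mathbb S_6$. If it had order $3$, then $V$ would be a plane over $\F_4$. The determinant on $C_T(\bar B)$, a subgroup of index at most $2$ in $T$, would contradict \eqref{star}. So $\bar B\cong\Z_5$ or $\Z_3\times\Z_3$.

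If $\bar B\cong\Z_5$, then \eqref{star} forces $\bar T$ to be its full normalizer, of order $20$. The orbits of $T$ on $V\setminus\{0\}$ have lengths $5$ and $10$. For each $v\ne0$ we have $\dim Y=4$ and $T\subseteq G_Y$.

If $\bar B\cong\Z_3\times\Z_3$, then $V$ is the orthogonal sum of two nonisomorphic irreducible $B$-modules, which $T$ interchanges. The orbits of $T$ have lengths $6$ and $9$. Correspondingly, $(\dim Y,|\lambda_v^B|)$ is $(2,3)$ or $(4,9)$.

In all cases \eqref{dagger} gives $[G:G_{\lambda_v}]\ge t|v^T|$, so $\xi_v$ is irreducible. We obtain the degrees $5t,10t$ or $6t,9t$, whose $2$-parts are at most $\chi(1)_2$. Every $B$-submodule of $V$ is nondegenerate, so $R\ne0$ implies $\kappa\ge3$. Hence $W\ge12t$ by \eqref{eq-room}.

\medbreak\emph{Case $e=8$.} Here $V$ is a hermitian space of dimension $3$ over $\F_4$. The group $\bar T$ lies in the normalizer of $\bar B$, which is $\GU_3(2).2$ and has order $1296=2^43^4$. It preserves the quadratic form over $\F_2$ given by the hermitian norm. This form has Witt index $2$, with $27$ nonzero singular vectors and $36$ nonsingular ones.

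For $v\ne0$ we have $\dim Y=2$ and $|\lambda_v^B|=3$, so $[G:G_{\lambda_v}]\ge12t$ by \eqref{dagger}. Each orbit length $|v^T|$ is therefore at least $12$. It is also a multiple of $3$ and a divisor of $1296$. So $|v^T|=27$ for singular $v$, and $|v^T|\in\{12,18,24,36\}$ for nonsingular $v$. By Lemma \ref{xi} (ii), the degrees of the constituents of $\xi_v$ lie in
$$\{27t/2,\ 27t\}\qquad\text{and}\qquad\{12t,\ 18t,\ 24t,\ 36t\},$$
respectively. These sets are disjoint, and their integer elements have $2$-part at most $8t_2\le\chi(1)_2$.

Finally, $R^\perp$ has dimension at least $3$ over $\F_2$, so it contains both a nonzero singular vector and a nonsingular vector. For $v\in R^\perp$ we have $t|v^T|\le t\kappa|R^\perp|\le W$. This gives the two required degrees.\qed

\section{The Taketa inequality}\label{proof}

\begin{proof}[Proof of Theorem \ref{thm-weight}] Let $\chi$ have weight $W$ and level $j$. We must find $j+1$ elements of $\Delta$ that are at most $W$.

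We construct characters $\chi_j=\chi,\chi_{j-1},\dots$, where $\chi_l$ has level $l$ and weight at most $W$. We stop at the first index $i$ for which one of the following holds:
\begin{itemize}
\item[(A)] $\chi_i(1)>b_{i-1}$;
\item[(B)] $i\ge2$ and $\chi_i(1)\le b_{i-2}$.
\end{itemize}
Condition (A) always holds at level $0$. If we do not stop at $l$, then $\chi_l$ is low, and we take for $\chi_{l-1}$ the character given by Proposition \ref{descent}. By Lemma \ref{xi} (iii), the prime $r$ chosen at the first step can be used at all later steps. Thus
\begin{equation}\label{chain}\chi_i(1)_r<\chi_{i+1}(1)_r<\dots<\chi_j(1)_r,\qquad\chi_l(1)>b_{l-2}\quad(i<l\le j).\end{equation}

Suppose (A) holds. Then $b_{i-1}<W$, so $b_{i-1}=d_{i-1}$. By \eqref{chain}, the degrees $\chi_i(1),\dots,\chi_j(1)$ are distinct and lie in $(d_{i-1},W]$. Together with $d_0,\dots,d_{i-1}$ they give $j+1$ elements.

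Suppose (B) holds. Proposition \ref{two} gives two degrees in $(b_{i-2},W]$; in particular $b_{i-2}=d_{i-2}$. If $i<j$, the prime in that proposition is $r$, by Lemma \ref{xi} (iii).

Let $i<l\le j$, and let $T$, $t$ and $\theta$ be attached to $\chi_l$ as in Section \ref{low}. The character $\chi_{l-1}$ is low, so Lemma \ref{xi} (ii) shows that $N_{l-2}\not\subseteq T$. Hence $t>b_{l-2}$ and
$$\chi_l(1)\ge t\theta(1)>2b_{i-2}.$$
Also $\chi_l(1)_r>\chi_i(1)_r$. So $\chi_l(1)$ differs from both degrees of Proposition \ref{two}. Together with $d_0,\dots,d_{i-2}$, we have found $(i-1)+2+(j-i)=j+1$ elements.\end{proof}

\begin{corollary}\label{cor-main} Let $N$ be a normal subgroup of a finite group $G$. Then
$$\al(N)\le|\cd(G|N_0)|\le|\cd(G|N)|.$$
If $N_j\neq1$, then $N_j$ acts trivially in every monomial representation of $G$ of degree less than $d_j$, and in every permutation representation of degree at most $d_j$.\end{corollary}

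\begin{proof} If $N_j\ne1$, some irreducible character has level at least $j$. Its weight is finite, so $d_j<\infty$ by Theorem \ref{thm-weight}. This gives the first assertion. Now that the theorem is proved, Lemma \ref{basic} holds for every $W$. Parts (a) and (b), with $W\ge d_j$, give the second assertion.\end{proof}

For solvable $N$ we have $N_j=N^{(j)}$, so this proves Theorem \ref{main} (i) and (ii). In that case no nonabelian chief factor occurs in the argument, and Lemma \ref{simple} is never used.

\begin{remark} The groups $\Z_2$, $\mathbb S_3$, $\mathbb S_4$ and $\GL_2(3)$ attain the bound for one, two, three and four degrees. For many degrees a logarithmic bound is conjectured; see \cite{Mo}. Our argument does not address that conjecture, even for $p$-groups.\end{remark}

\section{Fusion categories and Hopf algebras}\label{fusion}

We refer to \cite{DGNO, ENO} for the notions used in this section.

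\subsection{Equivariantizations and extensions}

\begin{corollary}\label{cor-fusion} Suppose that a fusion category $\C$ has a fusion subcategory equivalent to $\Rep G$. Then $\al(G)\le|\cd(\C)|$, and every solvable normal subgroup of $G$ has derived length at most $|\cd(\C)|$. This applies in the following cases:
\begin{itemize}
\item $\C=\D^G$ is an equivariantization of a fusion category $\D$;
\item $\C=\C(\Gamma,\omega,G,\alpha)$ is a group-theoretical category;
\item $\C=\Rep H$, where the semisimple Hopf algebra $H$ has $kG$ as a quotient, for instance an abelian extension $k\to k^\Gamma\to H\to kG\to k$.
\end{itemize}\end{corollary}

\begin{proof} We have $\cd(G|N)\subseteq\cd(G)\subseteq\cd(\C)$ for every normal subgroup $N$, so Corollary \ref{cor-main} applies. In the three cases listed, $\Rep G$ is formed by the equivariant structures on multiples of the unit object, by the bimodules supported on $G$, and by the $H$-modules that factor through $kG$, respectively.\end{proof}

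\subsection{Braided fusion categories} Let $\C$ be a braided fusion category with a Tannakian subcategory $\Rep G$. The de-equivariantization $\C_G$ is a braided $G$-crossed category. Its neutral component $\C^0_G$ is the category of local modules over the algebra $k^G\in\Rep G$. We say that $\C$ is a \emph{gauging} of $\C^0_G$ by $G$.

When $\Rep G$ is a maximal Tannakian subcategory, $\C_G^0$ is the \emph{core} of $\C$ \cite[Section 5]{DGNO}. Natale \cite[Theorem 1.1]{Na} proved that the core of a weakly group-theoretical braided fusion category is either pointed, or the product of a pointed category and an Ising category.

\begin{theorem}\label{braided} Let $\C$ be a braided fusion category with $n$ irreducible degrees. There are braided fusion categories
$$\C=\C_0,\ \C_1,\ \dots,\ \C_u,$$
where $\C_u$ is the core of $\C$ and $\C_{i-1}$ is a gauging of $\C_i$ by a group $G_i$, such that each $G_i$ is abelian or semisimple and at most $n$ of them are abelian.

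If $\C$ is solvable, then all the $G_i$ are abelian, $u\le n$, and $\C_u$ is pointed or the product of a pointed category and an Ising category.\end{theorem}

\begin{proof} Let $\Rep G\subseteq\C$ be a maximal Tannakian subcategory. By Corollary \ref{cor-fusion} and Subsection \ref{length}, there is a normal series
$$G=K_0\supsetneq K_1\supsetneq\dots\supsetneq K_u=1$$
whose factors $G_i=K_{i-1}/K_i$ are abelian or semisimple, at most $n$ of them being abelian.

Let $\C_i$ be the category of local modules over $k^{G/K_i}$ in $\C$. Then $\C_0=\C$ and $\C_u$ is the core. The category $\C_{i-1}$ contains $\Rep K_{i-1}$, and hence $\Rep G_i$, as a Tannakian subcategory. The regular algebra of $\Rep G_i$ is $k^{G/K_i}$, viewed as an algebra over $k^{G/K_{i-1}}$. Its local modules in $\C_{i-1}$ are its local modules in $\C$ \cite[Section 3]{DMNO}. So $\C_{i-1}$ is a gauging of $\C_i$ by $G_i$.

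If $\C$ is solvable, then so is $\Rep G$, and hence so is $G$ \cite[Proposition 4.5]{ENO}. All the $G_i$ are then abelian. The description of the core is the theorem of Natale quoted above.\end{proof}

For example, a solvable braided fusion category with $\cd(\C)=\{1,p\}$, the situation considered in \cite{NP}, is obtained from a pointed category by at most two abelian gaugings. Here there is no Ising factor, because $\C$ is integral \cite[Theorem 1.1]{Na}.

\begin{thebibliography}{DMNO}

\bibitem[Be]{Be} T. R. Berger, \emph{Characters and derived length in groups of odd order}, J. Algebra \textbf{39} (1976), 199--207.

\bibitem[CB]{CB} \emph{Canonical and Brauer character degrees relative to normal subgroups}, preprint, arXiv:2612.06490.

\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. \textbf{677} (2013), 135--177.

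\bibitem[DGNO]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, \emph{On braided fusion categories I}, Selecta Math. \textbf{16} (2010), 1--119.

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych and V. Ostrik, \emph{Weakly group-theoretical and solvable fusion categories}, Adv. Math. \textbf{226} (2011), 176--205.

\bibitem[Ge]{Ge} P. G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra \textbf{46} (1977), 54--101.

\bibitem[Gl]{Gl} D. Gluck, \emph{Bounding the number of character degrees of a solvable group}, J. London Math. Soc. (2) \textbf{31} (1985), 457--462.

\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., Providence, 1998.

\bibitem[Is1]{Is75} I. M. Isaacs, \emph{Character degrees and derived length of a solvable group}, Canad. J. Math. \textbf{27} (1975), 146--151.

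\bibitem[Is2]{Is} I. M. Isaacs, \emph{Character theory of finite groups}, Academic Press, New York, 1976.

\bibitem[IK]{IK} I. M. Isaacs and G. Knutson, \emph{Irreducible character degrees and normal subgroups}, J. Algebra \textbf{199} (1998), 302--326.

\bibitem[Ke]{Ke} T. M. Keller, \emph{Orbit sizes and character degrees, III}, J. Reine Angew. Math. \textbf{545} (2002), 1--17.

\bibitem[LS]{LS} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem[Le]{Le} M. L. Lewis, \emph{Derived lengths of solvable groups having five irreducible character degrees. I}, Algebr. Represent. Theory \textbf{4} (2001), 469--489.

\bibitem[MW]{MW} O. Manz and T. R. Wolf, \emph{Representations of solvable groups}, London Math. Soc. Lecture Note Ser. \textbf{185}, Cambridge Univ. Press, 1993.

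\bibitem[Mo]{Mo} A. Moret\'o, \emph{Methods and questions in character degrees of finite groups}, arXiv:2209.09221.

\bibitem[Na]{Na} S. Natale, \emph{The core of a weakly group-theoretical braided fusion category}, Internat. J. Math. \textbf{29} (2018), arXiv:1704.03523.

\bibitem[NP]{NP} S. Natale and J. Y. Plavnik, \emph{On fusion categories with few irreducible degrees}, Algebra Number Theory \textbf{6} (2012), 1171--1197.

\bibitem[Ta]{Ta} K. Taketa, \emph{\"Uber die Gruppen, deren Darstellungen sich s\"amtlich auf monomiale Gestalt transformieren lassen}, Proc. Imp. Acad. Tokyo \textbf{6} (1930), 31--33.

\bibitem[TI]{TI} \emph{All finite solvable groups satisfy the Taketa inequality}, preprint, arXiv:1704.06858.

\end{thebibliography}

\end{document}
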